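\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{ass}{Assumption}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\medskip\noindent\textbf{Definition: }}
\newcommand\rem{\medskip\noindent\textbf{Remark: }}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\Hy{\mathcal{H}}
\newcommand\osc{\operatorname{osc}}

\title{Positive Lyapunov exponents for quasiperiodic cocycles at all energies and all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} Small analytic quasiperiodic Schr\"odinger cocycles are conjugate to rotations for many energies if the frequency vector satisfies an arithmetical condition, and with two frequencies no condition is needed. We show that from three frequencies on (two in discrete time) the generic behaviour is the opposite one. For a typical analytic potential and a generic frequency vector, the Lyapunov exponent is positive at every energy and every nonzero coupling. At a given coupling, however small, the lattice operator has uniformly positive exponent on an open dense set of frequencies, and Anderson localization for almost every frequency in this set. We also prove that every analytic lattice potential which really depends on several frequencies has, for all but countably many couplings, no absolutely continuous spectrum at generic frequencies. The main tool is a formula for the adiabatic limit of the Lyapunov exponent.

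\tableofcontents

\section{Introduction}

Let $V$ be a real analytic function on $\T^d=\R^d/\Z^d$, let $\omega\in\R^d$ and $E,\lambda\in\R$. The associated Schr\"odinger cocycle is the solution of
\begin{equation}\label{cont}
\frac{d}{dt}X(t,\theta)=\begin{pmatrix}0&1\\ \lambda V(\theta+t\omega)-E&0\end{pmatrix}X(t,\theta),\qquad X(0,\theta)=I .
\end{equation}
It is called reducible if a continuous quasiperiodic change of variables makes the coefficients constant, and rotations reducible if such a change makes them antisymmetric. Its Lyapunov exponent is
$$L(\omega,\lambda V,E)=\lim_{t\to\infty}\frac1t\int_{\T^d}\log\|X(t,\theta)\|\,d\theta .$$
When $E$ is in the spectrum of $-\frac{d^2}{dt^2}+\lambda V(\theta+t\omega)$, the cocycle is not uniformly hyperbolic \cite{J}, so a positive exponent excludes both kinds of reducibility. We will treat at the same time the lattice operator
\begin{equation}\label{disc}
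(H_{\alpha,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda V(\theta+n\alpha)\psi_n,\qquad \theta,\alpha\in\T^\nu ,
\end{equation}
whose exponent $L(\alpha,\lambda V,E)$ is defined in the same way from the transfer matrices. A torus $\T^\nu$ in \eqref{disc} corresponds to $d=\nu+1$ in \eqref{cont}.

\bigskip\noindent
At small coupling, the reference result is the following, which completes the work of Dinaburg and Sinai \cite{DiS}.

\begin{thm}[Eliasson \cite{El}]\label{eliasson}
Let $\omega$ be diophantine and $V$ analytic. There is $\lambda_0(\omega,V)>0$ such that for $|\lambda|<\lambda_0$ the cocycle \eqref{cont} is reducible whenever its rotation number is diophantine or rational with respect to $\omega$, and the spectrum is purely absolutely continuous. For arbitrary $\lambda$ the same holds at high energies.
\end{thm}

\noindent
Much work has gone into finding out what is really required of $\omega$. Chavaudret and Marmi \cite{CM} obtained reducibility when $|\langle k,\omega\rangle|\geq\kappa/G(|k|)$ with $\int^\infty t^{-2}\log G(t)\,dt<\infty$, under a similar condition on the rotation number. For $d=2$, or $\nu=1$, much of the theory holds for \emph{every} irrational frequency. Avila, Fayad and Krikorian \cite{AFK} proved rotations reducibility on a set of energies of positive measure, and Hou and You \cite{HY} proved almost reducibility (see also \cite{WZ}).

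Less is known with more frequencies. Bourgain \cite{B02} showed for $\nu=2$ that at small coupling a part of the spectrum can be pure point, for a set of small frequencies of positive measure. Hou, Wang and Zhou \cite{HWZ} found absolutely continuous spectrum for some classes of Liouvillean vectors. They also report a counterexample of Avila and Jitomirskaya, which we know only through their account: for certain super-Liouvillean $\alpha\in\T^2$, a typical analytic potential has no absolutely continuous spectrum. That statement concerns almost every energy and special frequencies. It leaves open whether a small potential must always have some energy with zero exponent, and whether a small potential with a diophantine frequency must keep some absolutely continuous spectrum.

\bigskip\noindent
We show that the answer to both questions is no. Below, $C^\omega_r$ is the usual Banach space of real functions analytic in a strip of width $r>0$, and ``typical'' implies both Baire generic and prevalent (see section \ref{defnot}). We write $\R^*=\R\setminus\{0\}$.

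\begin{thm}\label{main}
Let $d\geq3$ and let $V\in C^\omega_r(\T^d)$ be typical. For every compact set $K\subset\R\times\R^*$, there is an open dense set of $\omega\in\R^d$ for which
$$\inf_{(E,\lambda)\in K}L(\omega,\lambda V,E)>0 .$$
In particular, for a residual set of $\omega$,
$$L(\omega,\lambda V,E)>0\qquad\text{for all }E\in\R\text{ and all }\lambda\neq0 .$$
\end{thm}

\noindent
The rotation number takes every value of $[0,\infty)$ on the spectrum \cite{JM}. Thus, for a generic $\omega$, no condition on the rotation number, no smallness of $\lambda$ and no lower bound on $E$ can guarantee reducibility or rotations reducibility. On the lattice the spectrum is compact, and the conclusion reaches diophantine frequencies.

\begin{thm}\label{maindisc}
Let $\nu\geq2$ and let $V\in C^\omega_r(\T^\nu)$ be typical. The conclusions of Theorem \ref{main} hold for \eqref{disc}. In particular, for every $\lambda\neq0$ there is an open dense set $\Omega\subset\T^\nu$ such that $\inf_{E\in\R}L(\alpha,\lambda V,E)>0$ for all $\alpha\in\Omega$. For each $\theta$ and almost every $\alpha\in\Omega$, the operator $H_{\alpha,\theta}$ has pure point spectrum with exponentially decaying eigenfunctions.
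\end{thm}

\noindent
So complete localization occurs at arbitrarily weak coupling, for a set of diophantine frequencies which has positive measure in every open set. Positivity at all energies and all couplings was obtained by Avila \cite{A09} for a dense set of limit-periodic potentials. We know of no earlier analytic quasiperiodic example.

\bigskip\noindent
We have two results for individual potentials. The first concerns the two-frequency almost Mathieu operator.

\begin{thm}\label{amo}
Let $V(\theta)=2\cos2\pi\theta_1+2\cos2\pi\theta_2$, let $\lambda\neq0$ and let $\alpha_2$ be irrational. There is $c>0$ such that $L(\alpha,\lambda V,E)\geq c$ for all $E\in\R$ and all $\alpha$ in a neighbourhood of $(0,\alpha_2)$.
\end{thm}

\noindent
The second shows that the theorem of \cite{AFK} extends to no other analytic potential than those it already covers.

\begin{thm}\label{every}
Let $V$ be real analytic on $\T^\nu$ and not of the form $v(\langle k,\theta\rangle)$ with $k\in\Z^\nu$. There is a countable set $\mathcal E\subset\R$ such that for each $\lambda\notin\mathcal E$ and a residual set of $\alpha$, one has $L(\alpha,\lambda V,E)>0$ for almost every $E$. If $V$ is a trigonometric polynomial, then $\mathcal E=\{0\}$ and one residual set serves for all $\lambda\neq0$.
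\end{thm}

\noindent
For rationally independent $\alpha$, this means that no $H_{\alpha,\theta}$ has absolutely continuous spectrum \cite{LS}. Explicit frequencies with a doubly exponential approximation function are given in section \ref{choices}. We do not know whether ``almost every $E$'' can be replaced by ``every $E$'' in Theorem \ref{every}, and we do not determine the exact arithmetical threshold.

\bigskip\noindent
Let us describe the proof of Theorems \ref{main} and \ref{maindisc}. At a rational frequency the cocycle is a family of periodic systems, with monodromy $M(\theta)$. If the period is long but the frequency also satisfies a short resonance, then the spectral bands move with $\theta$ by more than their length. Every energy is then hyperbolic for some $\theta$ (section \ref{moving}). Moving bands off an energy is also the idea of \cite{A09}, and frequencies with two widely separated scales go back to Yoccoz \cite{Y}.

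We then let $\theta$ drift slowly, as in \cite{B02}. The difficulty is that the exponent is in general discontinuous at rational frequencies. The growth gained in one hyperbolic zone can be cancelled in the next, if the elliptic zone between them satisfies a Bohr--Sommerfeld condition. The usual remedy is to discard the resonant energies, as in \cite{SS}; see \cite{FK} for adiabatic asymptotics with two frequencies. We observe that with one more frequency, the action of an elliptic zone varies from one orbit to the next. This produces phases at which there is no cancellation at all, and plurisubharmonicity spreads the conclusion to most phases (section \ref{step}). The Goldstein--Schlag iteration carries it to infinite time (section \ref{iteration}). Finally, constancy of an action is a condition of infinite codimension on $V$, so it can be excluded for all $E$ and $\lambda$ at once (section \ref{verif}).

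\section{The adiabatic step}\label{step}

In this section we compute the growth of a cocycle with a small frequency $\delta\gamma$ over a time of order $1/\delta$.

\subsection{Definitions and notations}\label{defnot}

We put $|k|=\sum|k_j|$ and $\|x\|_\T=\operatorname{dist}(x,\Z)$. The space $C^\omega_r(\T^d)$ consists of the real functions with $\sum_k|\hat V(k)|e^{2\pi|k|r}<\infty$. It is a separable Banach space. The letters $C,c$ denote positive constants which may change from line to line.

\Def A closed subset of $C^\omega_r$ is \emph{thin} if there is a finite-dimensional subspace $Y\neq\{0\}$ such that it meets every translate of $Y$ in a Lebesgue null set. A property holds for \emph{typical} $V$ if it holds outside a countable union of thin sets.

\medskip\noindent
Thin sets are nowhere dense and Haar null, so typical properties are residual and prevalent.

For $\alpha\in\T^\nu$ and $A:\T^\nu\to SL(2,\R)$ we write
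$$A_N(\theta)=A(\theta+(N-1)\alpha)\cdots A(\theta),\qquad L_N=\frac1N\int_{\T^\nu}\log\|A_N\|\,d\theta,$$
and $L(\alpha,A)=\lim L_N=\inf L_N$. We use the following three results.

\medskip\noindent\textbf{Avalanche principle} \cite{GS}. Let $A^1,\dots,A^m\in SL(2,\R)$ satisfy $\|A^j\|\geq\mu>m$ and $\log\|A^{j+1}\|+\log\|A^j\|-\log\|A^{j+1}A^j\|<\frac12\log\mu$ for all $j$. Then
$$\Big|\log\|A^m\cdots A^1\|+\sum_{j=2}^{m-1}\log\|A^j\|-\sum_{j=1}^{m-1}\log\|A^{j+1}A^j\|\Big|\leq C\frac m\mu .$$

\noindent\textbf{Continuity} (\cite{B05} for Schr\"odinger cocycles, \cite{P} in general). On cocycles which are holomorphic and bounded in a given strip, with the uniform norm, $L$ is jointly continuous at every $(\alpha,A)$ such that $\langle k,\alpha\rangle\notin\Z$ for all $k\neq0$.

\medskip\noindent\textbf{Localization} (\cite{BG} and \cite[Chapter 10]{Bbook}; the proofs are local in $\alpha$). If $V$ is analytic and $\inf_EL(\alpha,\lambda V,E)>0$ for $\alpha$ in an open set, then for each $\theta$ and almost every $\alpha$ in this set, $H_{\alpha,\theta}$ has pure point spectrum with exponentially decaying eigenfunctions.

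\medskip\noindent
We also need a classical property of subharmonic functions.

\begin{lem}\label{sub}
\begin{enumerate}
\item Let $J\subset\R$ be a compact interval and $\mathcal U$ a connected open neighbourhood of $J$ in $\C$. There is $C$ such that $\int_J|v|\leq C\inf_J|v|$ for every subharmonic $v\leq0$ on $\mathcal U$.
\item Let $\mathcal Q\subset\R^\nu$ be a closed cube of side $2\eta$, and let $v\leq0$ be plurisubharmonic on the concentric polydisc of radius $2\eta$. The mean of $|v|$ over $\mathcal Q$ is at most $C_\nu\inf_{\mathcal Q}|v|$.
\end{enumerate}
\end{lem}

\dem The subharmonic functions $v\leq0$ with $\sup_Jv\geq-1$ form a bounded subset of $L^1_{loc}(\mathcal U)$. Their Riesz masses and their harmonic parts near $J$ are therefore uniformly bounded, and so is $\int_J|v|$. Homogeneity gives the first statement. For the second, rescale to $\eta=1$ and apply the first in each variable in turn. $\Box$

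\bigskip\noindent
For the rest of this section we fix $\gamma\in\R^\nu$, positive numbers $\delta_n\to0$, and analytic maps $M_n,M:\T^\nu\to SL(2,\R)$ such that $M_n\to M$ uniformly on a closed complex strip around $\T^\nu$. No rate of convergence is assumed. Let $\ell(\theta)\geq0$ be the logarithm of the spectral radius of $M(\theta)$; it is continuous on the strip. For real $\theta$ we put
$$\Delta=\operatorname{tr}M,\qquad \Hy=\{|\Delta|>2\},\qquad \varphi=\arccos\big(\max(-1,\min(1,\Delta/2))\big).$$
On the real torus, $\ell>0$ exactly on $\Hy$.

\Def The \emph{segment} $(\theta,T)$ is the path $\theta+s\gamma$, $0\leq s\leq T$. It is \emph{simple} if all zeros of $s\mapsto\Delta(\theta+s\gamma)^2-4$ in $[0,T]$ are simple. It is a \emph{passage} if it is simple, has both ends in $\Hy$, and carries exactly two zeros. Its \emph{action} is
$$S(\theta,T)=\int_0^T\varphi(\theta+s\gamma)\,ds .$$

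\begin{ass}\label{A1}
For every $T>0$ and almost every $\theta$, the segment $(\theta,T)$ is simple.
\end{ass}

\begin{ass}\label{A2}
If $(\theta,T)$ is a passage, then $S(\cdot,T)$ is not constant on any neighbourhood of $\theta$.
\end{ass}

\rem If $\nu=1$, one can only slide a passage along itself. This does not change the action when $\Delta$ has the same sign at both ends, so Assumption \ref{A2} fails as soon as there is such a passage. This is where the number of frequencies matters.

\subsection{Slowly varying products}

For $a<b$, let $P_n(a,b;\theta)$ be the product of the matrices $M_n(\theta+j\delta_n\gamma)$ over the integers $j$ with $a\leq j\delta_n<b$, larger $j$ standing on the left. We compare
$$u_n(a,b;\theta)=\delta_n\log\|P_n(a,b;\theta)\|\qquad\text{with}\qquad\Lambda(a,b;\theta)=\int_a^b\ell(\theta+s\gamma)\,ds .$$
For $\theta\in\Hy$, let $\xi(\theta)\in\R/\pi\Z$ be the expanding eigendirection of $M(\theta)$. Lift the projective action of $M(\theta)$ to a family of homeomorphisms $F_\theta$ of $\R$, continuous in $\theta\in\R^\nu$, and let $f(\theta)$ be the translation number of $F_\theta$. The function $f$ is continuous. For $M_n$ we take the lifts close to $F_\theta$, and these define lifts of the products $P_n$.

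\begin{lem}\label{slow}
Let $a<b$ and let $B\subset\R^\nu$ be compact. As $n\to\infty$:
\begin{enumerate}
\item $u_n(a,b;\theta)\leq\Lambda(a,b;\theta)+o(1)$, uniformly on the complex strip.
\item If $B+[a,b]\gamma\subset\Hy$, then $P_n(a,b;\theta)$ expands the direction $\xi(\theta+a\gamma)$ by the factor $\exp\big(\delta_n^{-1}(\Lambda(a,b;\theta)+o(1))\big)$ and sends it to $\xi(\theta+b\gamma)+o(1)$, uniformly on $B$.
\item The lift of $P_n(a,b;\theta)$ moves each $x\in\R$ by $\delta_n^{-1}\big(\int_a^bf(\theta+s\gamma)\,ds+o(1)\big)$, uniformly in $x$ and in $\theta\in B$.
\end{enumerate}
\end{lem}

\dem Fix $m$ and cut the product into blocks of $m$ factors and a bounded remainder. A block starting at $\theta'$ equals $M(\theta')^m+o(1)$. Triangularization in an orthonormal basis gives $\|M(\theta')^m\|\leq Cme^{m\ell(\theta')}$. For real $\theta'$ we also have $|F_{\theta'}^m(x)-x-mf(\theta')|\leq\pi$. Summing over the blocks gives Riemann sums, and statements 1 and 3 follow up to an error $O(m^{-1}\log m)$, with $m$ arbitrary.

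For statement 2, write each factor in unit eigenbases of $M$ at the current point and at the next one. It becomes $\operatorname{diag}(\pm e^{\ell},\pm e^{-\ell})+o(1)$, with $\ell$ bounded away from $0$. A cone of fixed small aperture around the first axis is invariant for large $n$. In this cone each factor multiplies the first coordinate by $\pm e^{\ell+o(1)}$. $\Box$

\subsection{Crossing one elliptic zone}

The next proposition finds phases at which the two hyperbolic zones around a passage are exactly aligned.

\begin{prop}\label{one}
Suppose Assumption \ref{A2} holds. Let $a<a'<b'<b$ and $\theta_0$ be such that $\theta_0+[a,a']\gamma$ and $\theta_0+[b',b]\gamma$ lie in $\Hy$, and $(\theta_0+a'\gamma,b'-a')$ is a passage. Let $B$ be a real neighbourhood of $\theta_0$ and $\epsilon>0$. For all large $n$ there is $\theta_n\in B$ with
$$u_n(a,b;\theta_n)\geq\Lambda(a,b;\theta_0)-2\Lambda(a',b';\theta_0)-\epsilon .$$
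\end{prop}

\dem We may take for $B$ a closed ball so small that the hypotheses hold at all its points, and that $\Lambda(a,b;\cdot)$ and $\Lambda(a',b';\cdot)$ vary by less than $\epsilon/4$ on it.

The set of $(\theta,s)\in B\times[a',b']$ with $|\Delta(\theta+s\gamma)|<2$ is connected. On it, $M(\theta+s\gamma)$ is conjugate in $SL(2,\R)$ to the rotation of angle $\pm\varphi$, with a constant sign, so $f\mp\varphi\in\pi\Z$. On the rest of $B\times[a',b']$, both $f$ and $\varphi$ are in $\pi\Z$. By continuity $f\mp\varphi$ is constant on $B\times[a',b']$. By Assumption \ref{A2}, the function $\int_{a'}^{b'}f(\theta+s\gamma)\,ds$ is therefore not constant on $B$.

Let $x_n:B\to\R$ be a continuous lift of the direction $P_n(a,a';\theta)\,\xi(\theta+a\gamma)$. By Lemma \ref{slow}.2, its oscillation on $B$ stays bounded. Let $y_n(\theta)$ be the image of $x_n(\theta)$ under the lift of $P_n(a',b';\theta)$. By Lemma \ref{slow}.3, the oscillation of $y_n$ on $B$ tends to infinity. So for large $n$ the intermediate value theorem gives $\theta_n\in B$ with $y_n(\theta_n)=\xi(\theta_n+b'\gamma)$ modulo $\pi$.

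At this phase, follow a vector of direction $\xi(\theta_n+a\gamma)$. Lemma \ref{slow}.2 applies to it on $[a,a']$ and again on $[b',b]$. In between, its length is divided by at most $\|P_n(a',b';\theta_n)^{-1}\|=\|P_n(a',b';\theta_n)\|$. With Lemma \ref{slow}.1,
$$u_n(a,b;\theta_n)\geq\Lambda(a,a';\theta_n)-\Lambda(a',b';\theta_n)+\Lambda(b',b;\theta_n)-o(1).\ \Box$$

\subsection{Crossing several elliptic zones}

\begin{prop}\label{several}
Under Assumptions \ref{A1} and \ref{A2}, for every $T>0$,
$$u_n(0,T;\cdot)\to\Lambda(0,T;\cdot)\quad\text{in }L^1(\T^\nu).$$
\end{prop}

\dem The functions $u_n$ are uniformly bounded, so it suffices to prove convergence in measure near almost every $\theta_0$. By Assumption \ref{A1}, $\Delta^2\not\equiv4$. We may thus suppose that $(\theta_0,T)$ is simple and that $\Delta^2\neq4$ at its ends. Let $m$ be the number of components of $\{s\in[0,T]:\theta_0+s\gamma\in\Hy\}$; we call them hyperbolic zones. If $m=0$, then $\Lambda=0$ at real points near $\theta_0$, and Lemma \ref{slow}.1 suffices because $u_n\geq0$.

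If $m\geq1$, choose $0=t_0<t_1<\dots<t_m=T$ so that, for $0<i<m$, the point $t_i$ lies between the $i$-th zone and the next one, with $|\Delta(\theta_0+t_i\gamma)|<2$. For $\theta$ in a small open neighbourhood $O$ of $\theta_0$, the segment remains simple and each $[t_{i-1},t_i]$ still contains exactly one zone.

\medskip\noindent\emph{One or two zones.} Let $[a,b]$ be $[t_{i-1},t_i]$ or $[t_{i-1},t_{i+1}]$, and write $u_n,\Lambda$ for the functions attached to $[a,b]$. We claim that for every $\theta\in O$ and every real neighbourhood $B$ of $\theta$,
\begin{equation}\label{somewhere}
\liminf_n\ \sup_Bu_n\geq\Lambda(\theta).
\end{equation}
Indeed, $\ell$ vanishes outside the zones. So we can choose a compact interval in each of the one or two zones, in such a way that the rest of $[a,b]$ contributes less than $\epsilon$ to $\Lambda(\theta)$. On the convex hull of these intervals, apply Lemma \ref{slow}.2 (one zone) or Proposition \ref{one} (two zones), at phases close to $\theta$. By Lemma \ref{slow}.1 and the identity $\|P^{-1}\|=\|P\|$, the two outer pieces of $[a,b]$ change $u_n$ by $O(\epsilon)$. This proves \eqref{somewhere}.

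Now fix $\epsilon>0$. Take $\eta$ so small that $\Lambda$ varies by less than $\epsilon$ on every polydisc of radius $2\eta$ with real centre. Let $\mathcal Q\subset O$ be a cube of side $2\eta$ and centre $\theta$. For large $n$, the plurisubharmonic function $v_n=u_n-\Lambda(\theta)-2\epsilon$ is nonpositive on the polydisc by Lemma \ref{slow}.1, and $\inf_{\mathcal Q}|v_n|\leq3\epsilon$ by \eqref{somewhere}. By Lemma \ref{sub}, the mean of $|u_n-\Lambda|$ over $\mathcal Q$ is at most $C\epsilon$, with $C$ depending only on $\nu$. Covering a compact subset of $O$ by a grid of such cubes, we obtain $u_n\to\Lambda$ in $L^1_{loc}(O)$.

\medskip\noindent\emph{Three zones or more.} Shrink $O$ so that $\Lambda(t_{i-1},t_i;\cdot)\geq2c>0$ on $O$ for all $i$. By the first part and the additivity of $\Lambda$, the matrices $P_n(t_{i-1},t_i;\theta)$ satisfy the hypotheses of the avalanche principle with $\log\mu=c/\delta_n$, outside a subset of $O$ whose measure tends to $0$. Hence $u_n(0,T;\cdot)$ converges in measure on $O$ to
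$$\sum_{i=1}^{m-1}\Lambda(t_{i-1},t_{i+1};\cdot)-\sum_{i=2}^{m-1}\Lambda(t_{i-1},t_i;\cdot)=\Lambda(0,T;\cdot).\ \Box$$

\section{Iteration, positivity and generic frequencies}

\subsection{Iteration}\label{iteration}

We pass to infinite time by the scheme of \cite{GS} and \cite{B05}, for frequencies which satisfy
\begin{equation}\label{DC}
\|\langle k,\alpha\rangle\|_\T\geq\kappa\,\delta\,|k|^{-\tau}\qquad\text{for all }k\in\Z^\nu\setminus\{0\},
\end{equation}
with $\tau\geq1$ and $0<\delta\leq1$. We give the proof because we need the initial scale to be of order $1/\delta$, and no larger.

\begin{lem}\label{scales}
Let $A:\T^\nu\to SL(2,\R)$ be holomorphic and bounded by $C_0$ on a strip of width $h$. Let $\alpha$ satisfy \eqref{DC}, let $l>0$ and $\sigma=\frac1{4\tau}$. There are $C$ and $T_0$, depending only on $l,h,C_0,\kappa,\tau,\nu$, such that if $\delta N\geq T_0$, $L_N\geq2l$ and $L_N-L_{2N}\leq l/20$, then
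$$L(\alpha,A)\geq2L_{2N}-L_N-C(\delta N)^{-\sigma}.$$
\end{lem}

\dem Put $T=\delta N$ and $v_N=\frac1N\log\|A_N\|$. This function is plurisubharmonic and uniformly bounded on the strip. In each variable separately, its $j$-th Fourier coefficient is $O(1/|j|)$ \cite[Chapter 4]{Bbook}. Parseval's identity in the other variables gives $\sum_{|k|>J}|\hat v_N(k)|^2\leq C/J$. Moreover $|v_N(\theta+\alpha)-v_N(\theta)|\leq C/N$, so $\sum_k|\hat v_N(k)|^2\|\langle k,\alpha\rangle\|_\T^2\leq CN^{-2}$. With $J=T^{2\sigma}$, \eqref{DC} yields
\begin{equation}\label{var}
\int_{\T^\nu}|v_N-L_N|^2\leq\frac CJ+\frac{CJ^{2\tau}}{T^2}\leq CT^{-2\sigma}.
\end{equation}

Suppose that $T\geq T_0$ and
\begin{equation}\label{hyp}
L_N\geq l,\qquad L_N-L_{2N}\leq l/20 .
\end{equation}
Let $m=\lfloor T^\sigma\rfloor$. By \eqref{var}, outside a set of $\theta$ of measure $CT^{-\sigma}$, we have $|v_N-L_N|\leq l/20$ and $|v_{2N}-L_{2N}|\leq l/20$ at all the points $\theta+jN\alpha$, $0\leq j<2m$. There the avalanche principle applies to the matrices $A_N(\theta+jN\alpha)$ with $\log\mu=0.9\,lN$: the defects are at most $0.3\,lN$, and $\mu>2m$ because $N\geq T\geq T_0$. Integrating in $\theta$, we get
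$$|L_{m'N}-(2L_{2N}-L_N)|\leq CT^{-\sigma}\qquad\text{for }m'=m,\ 2m .$$
Thus, when $N$ is replaced by $mN$, the quantity $2L_{2N}-L_N$ changes by at most $3CT^{-\sigma}$, the new difference $L_N-L_{2N}$ is at most $2CT^{-\sigma}$, and $T$ is at least doubled. Initially $2L_{2N}-L_N\geq1.9\,l$. If $T_0$ is large, \eqref{hyp} therefore persists at every step, and the errors add up to $O((\delta N)^{-\sigma})$. $\Box$

\begin{thm}[Adiabatic limit]\label{adiab}
In the setting of section \ref{step}, suppose that Assumptions \ref{A1} and \ref{A2} hold, and that $\delta_n\gamma$ satisfies \eqref{DC} with $\delta=\delta_n$ and with $\kappa,\tau$ independent of $n$. Then
$$\lim_{n\to\infty}L(\delta_n\gamma,M_n)=\int_{\T^\nu}\ell(\theta)\,d\theta .$$
\end{thm}

\dem Fix $T$ and let $N=\lceil T/\delta_n\rceil$. By Proposition \ref{several} for $T$ and $2T$, the quantities $L_N$ and $L_{2N}$ of the cocycle $(\delta_n\gamma,M_n)$ both tend to $\int\ell$. Since $L\leq L_N$, this gives the upper bound and settles the case $\int\ell=0$. Otherwise, Lemma \ref{scales} with $l=\frac14\int\ell$ gives $\liminf L\geq\int\ell-CT^{-\sigma}$ for every $T\geq T_0$. $\Box$

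\bigskip\noindent
From now on $\nu\geq2$, and we fix $\gamma\in\R^\nu$ and $\kappa>0$ with $|\langle k,\gamma\rangle|\geq\kappa|k|^{-\nu}$ for all $k\neq0$.

\begin{lem}\label{deltas}
There is a sequence $\delta_n\to0$ such that $\delta_n\gamma$ satisfies \eqref{DC} with $\delta=\delta_n$ and $\tau=\nu+1$.
\end{lem}

\dem Let $\delta\in[\eta,2\eta]$ and $b=|\langle k,\gamma\rangle|$. If $\eta b\leq\frac14$, then $\|\delta b\|_\T=\delta b$ and the inequality for $k$ holds. Otherwise, the set of $\delta$ with $\|\delta b\|_\T<\epsilon$ has measure at most $2\epsilon(\eta b+2)/b\leq18\eta\epsilon$. Take $\epsilon=2\kappa\eta|k|^{-\nu-1}$ and sum over $k$. The excluded set has measure $O(\eta^2)$, which is less than $\eta$ for small $\eta$. $\Box$

\subsection{Periodic frequencies}\label{periodic}

We treat \eqref{cont} and \eqref{disc} together. We write $\omega$ for the frequency in both cases, and $\nu=d-1$ in the continuous case.

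\Def In the discrete case, a \emph{periodic frequency} is a point $\omega_0\in\T^\nu$ of finite order $Q\geq3$, and we put $\omega_\delta=\omega_0+\delta\gamma/Q$. In the continuous case it is a nonzero rational vector $\omega_0=p/Q$, with $p\in\Z^d$ primitive and $Q>0$. We then fix coordinates on $\T^d$, by a matrix of $GL(d,\Z)$, in which $p=(1,0,\dots,0)$. We identify $\T^\nu$ with $\{0\}\times\T^\nu$ and put $\omega_\delta=(1,\delta\gamma)/Q$.

\medskip\noindent
In both cases, the time $Q$ map at frequency $\omega_\delta$ is a cocycle $(\delta\gamma,M^\delta)$ over $\T^\nu$, and
\begin{equation}\label{timeQ}
L(\omega_\delta,\lambda V,E)=Q^{-1}L(\delta\gamma,M^\delta).
\end{equation}
The map $M^\delta$ depends continuously on $(\delta,E,\lambda)$, uniformly on a fixed complex strip. We apply section \ref{step} to $M=M^0$. This is the monodromy of the operator with $Q$-periodic potential $\lambda V(\theta+t\omega_0)$. The word \emph{orbit} will refer to the closed orbits of $\omega_0$.

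We recall three facts about a $Q$-periodic potential $W$. The first two belong to classical Floquet theory.
\begin{itemize}
\item[(F1)] The set $\{E:|\Delta|\leq2\}$ is a union of successive compact bands $B_1,B_2,\dots$, with $|\Delta|=2$ exactly at their endpoints. Each endpoint is a $1$-Lipschitz function of $W$ for the sup norm.
\item[(F2)] If $|\Delta|\leq2$ and $M\neq\pm I$, then $\partial_E\Delta\neq0$.
\item[(F3)] If $Q\geq1$, $|W|\leq R$ and $B_j$ meets $[-R,R]$, then $j\leq C_RQ$ and $|B_j|\leq C_R/Q$.
\end{itemize}
In (F3), the bound on $j$ follows from (F1) by comparison with $W=0$. The bound on the length follows from the inequalities of \cite{DeS}, which give $|B_j|\leq(2j-1)\pi^2/Q^2$ on the line and $|B_j|\leq2\pi/Q$ on the lattice. We write $B_j(\lambda V,\theta)$ for the bands of the potential $\lambda V(\theta+t\omega_0)$.

A function $g$ which is constant on each orbit will be called \emph{invariant}. Adding it to $V$ only shifts the energy on each orbit:
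\begin{equation}\label{shift}
M_{V+g}(E,\lambda,\theta)=M_V(E-\lambda g(\theta),\lambda,\theta).
\end{equation}

\subsection{Verification of Assumptions \ref{A1} and \ref{A2}}\label{verif}

\begin{lem}\label{transv}
Let $\Phi$ be a $C^1$ map from an open subset of $C^\omega_r\times\R^p$ to a finite-dimensional space. For typical $V$, there is no $t$ with $\Phi(V,t)=0$ and $\operatorname{rank}\partial_V\Phi(V,t)>p$.
\end{lem}

\dem At such a point $(V,t)$, choose a subspace $Y$ of dimension $p+1$ on which $\partial_V\Phi$ is injective, and a closed complement $Y'$. By the implicit function theorem, the nearby zeros of $\Phi$ satisfy $V=w+y(w,t)$, where $w\in Y'$ and $y$ is a $C^1$ map with values in $Y$. Let $w$ and $t$ range over small closed balls. The resulting set of $V$ is closed. It meets each translate of $Y$ in at most a $C^1$ image of a $p$-dimensional ball, so it is thin. By separability, countably many such neighbourhoods suffice. $\Box$

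\begin{prop}\label{typical}
Let $\omega_0$ be a periodic frequency. For typical $V$, the monodromy $M$ satisfies Assumptions \ref{A1} and \ref{A2} for all $(E,\lambda)\in\R\times\R^*$.
\end{prop}

\dem We begin with two remarks. First, $s\gamma$ is a rational vector only for $s=0$, because $\nu\geq2$. So if $\theta,\theta'\in\T^\nu$ are rational and lie on distinct orbits, no orbit meets both $\theta+\R\gamma$ and $\theta'+\R\gamma$. Second, the derivatives in $V$ computed below are linear maps which are continuous for the $C^1$ norm of the perturbation. As trigonometric polynomials are dense in $C^1$, their rank can be computed with smooth perturbations.

\medskip\noindent\emph{Assumption \ref{A1}.} Suppose it fails at $(V,E,\lambda)$. For some $T$, the set of $\theta$ such that $(\theta,T)$ is not simple has positive measure. This set is the projection of a compact semianalytic set. It is therefore subanalytic, and has nonempty interior \cite{BM}. Choose in it rational points $\theta_1,\theta_2,\theta_3$ on distinct orbits. There are points $x_i=\theta_i+s_i\gamma$ at which $\Delta=\pm2$ and $\partial_\gamma\Delta=0$, and they lie on distinct orbits. With the appropriate signs, define
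$$\Phi_i=(\Delta\mp2,\ \partial_\gamma\Delta)(x_i)\ \text{ if }M(x_i)\neq\pm I,\qquad\Phi_i=M(x_i)\mp I\ \text{ otherwise}.$$
We regard $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ as a function of $V$ and of $t=(E,\lambda,s_1,s_2,s_3)\in\R^5$. It vanishes at the given point. Let us show that perturbations supported near the orbit of $x_i$ give $\partial_V\Phi_i$ rank at least $2$.

In the first case we use invariant functions $g$. By \eqref{shift}, the derivative is
$$-\lambda\big(g\,\partial_E\Delta,\ \partial_\gamma g\,\partial_E\Delta+g\,\partial_\gamma\partial_E\Delta\big)(x_i).$$
The values $g(x_i)$ and $\partial_\gamma g(x_i)$ are arbitrary, and $\partial_E\Delta\neq0$ by (F2). So the rank is $2$.

In the second case, let $X(z)$ be the transfer matrix along the orbit up to time $z$. By variation of constants, the derivative of $M$ in a direction $g$ is
$$\lambda M\int_0^Qg(x_i+z\omega_0)\,X(z)^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}X(z)\,dz,$$
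with a sum over $0\leq z<Q$ in the discrete case. The kernel of the matrix under the integral consists of the initial data of the solutions which vanish at time $z$. It differs at two close (or consecutive) times, so these matrices span a space of dimension at least $2$.

Hence $\partial_V\Phi$ has rank at least $6>5$. There are countably many choices of the $\theta_i$, the signs and the cases, so Lemma \ref{transv} concludes.

\medskip\noindent\emph{Assumption \ref{A2}.} Suppose that $S(\cdot,T)$ is constant near a passage $(\theta,T)$. Since $\varphi$ is locally constant on $\Hy$, we may take $T$ rational. Choose rational points $\theta_1,\dots,\theta_4$ near $\theta$ on distinct orbits, and put $S_i=S(\theta_i,T)$. The set of $(V,E,\lambda)$ for which the four segments are passages is open. On it, $S_i$ is $C^1$: the two zeros are simple, and one can differentiate under the integral after rescaling the interval between them to $[0,1]$. As $\varphi$ is continuous, the derivative has no boundary terms. By \eqref{shift}, in an invariant direction $g$ it equals
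$$\lambda\int\frac{g\,\partial_E\Delta}{\sqrt{4-\Delta^2}}(\theta_i+s\gamma)\,ds,$$
the integral being taken between the two zeros. By (F2), $\partial_E\Delta$ has a constant sign there. Take $g\geq0$, positive at one point of this interval and zero on the three other segments. Then the derivative of $S_i$ is nonzero and the three others vanish.

Thus $\Phi=(S_i-S_4)_{i\leq3}$ vanishes at the given point and $\partial_V\Phi$ has rank $3$, while $t=(E,\lambda)\in\R^2$. Again there are countably many such maps, and Lemma \ref{transv} applies. $\Box$

\subsection{Moving the bands}\label{moving}

It remains to make the limit in Theorem \ref{adiab} positive for all parameters at once.

\begin{prop}\label{bands}
Let $U$ be a nonempty open set of frequencies and let $K\subset\R\times\R^*$ be compact. For $V$ outside a thin set, there is a periodic frequency $\omega_0\in U$ such that
\begin{equation}\label{notall}
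E\notin\bigcap_\theta B_j(\lambda V,\theta)\qquad\text{for all }(E,\lambda)\in K\text{ and all }j .
\end{equation}
\end{prop}

\dem Take a nonzero rational vector in $U$ (in a lift of $U$, in the discrete case), and an integer vector $k\neq0$ orthogonal to it. The hyperplane $k^\perp$ has dimension at least $2$ in the continuous case and at least $1$ in the discrete case. So $k^\perp\cap U$ contains a sequence of periodic frequencies whose periods $Q$ tend to infinity. For each of them, the set of $V$ violating \eqref{notall} is closed, by (F1), (F3) and the compactness of $K$. Let $\mathcal X$ be the intersection of these sets. We show that $\mathcal X$ is thin.

Choose phases $\theta_1,\dots,\theta_4$ with $\langle k,\theta_i\rangle=i/4$, and real trigonometric polynomials $g_1,\dots,g_4$ in the variable $\langle k,\theta\rangle$ such that $g_i(\theta_i)=1$ and $g_i(\theta_{i'})=0$ for $i'\neq i$. They are invariant for every frequency of our sequence. Fix $V$ and $R$, and suppose that $V+\sum y_ig_i$ violates \eqref{notall} at the frequency of period $Q$, with $y\in[-R,R]^4$. Then, for some $(E,\lambda)\in K$ and some $j$,
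$$E-\lambda y_i\in B_j(\lambda V,\theta_i),\qquad i=1,\dots,4 .$$
By (F3), $j\leq CQ$ and these bands have length at most $C/Q$. Let $(E',\lambda')$ be the point closest to $(E,\lambda)$ in a $1/Q$-net of $K$ with at most $CQ^2$ elements. By (F1), and since $|\lambda|$ is bounded below on $K$,
$$y_i=\frac{E'-\min B_j(\lambda'V,\theta_i)}{\lambda'}+O(1/Q).$$
So $y$ belongs to one of at most $CQ^3$ cubes of side $C/Q$ in $\R^4$. Their total volume is $O(1/Q)$, with constants independent of $Q$. Letting $Q\to\infty$, we see that $\mathcal X$ meets $V+\operatorname{span}(g_1,\dots,g_4)$ in a null set. $\Box$

\subsection{Positivity theorem}

\noindent\textbf{Proof of Theorems \ref{main} and \ref{maindisc}: }A typical $V$ satisfies the conclusion of Proposition \ref{typical} for all periodic frequencies, and that of Proposition \ref{bands} for all $U$ in a countable basis and all $K$ in a countable exhaustion of $\R\times\R^*$. Fix such a $V$, a nonempty open set $U$ and a compact set $K$. Let $\omega_0\in U$ satisfy \eqref{notall}.

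We claim that $\Hy\neq\emptyset$ for each $(E,\lambda)\in K$. Otherwise $\Delta^2-4\leq0$ everywhere, so all its zeros on lines are multiple. By Assumption \ref{A1}, some half-line $\theta+[0,\infty)\gamma$ then carries no zero. Along it $E$ is never the endpoint of a band, so it stays in one band $B_j$. The half-line is dense in $\T^\nu$, which meets every orbit. This contradicts \eqref{notall}. Therefore
\begin{equation}\label{pos}
\int_{\T^\nu}\ell>0\qquad\text{for all }(E,\lambda)\in K .
\end{equation}

Let $\delta_n$ be given by Lemma \ref{deltas}. Suppose that, along a subsequence, $L(\omega_{\delta_n},\lambda_nV,E_n)=0$ with $(E_n,\lambda_n)\in K$. We may assume that $(E_n,\lambda_n)$ converges to some $(E,\lambda)$. The maps $M_n=M^{\delta_n}$, taken at $(E_n,\lambda_n)$, converge on a strip to the monodromy at $(E,\lambda)$. Theorem \ref{adiab}, \eqref{timeQ} and \eqref{pos} give a contradiction. Thus, for large $n$, the frequency $\omega_{\delta_n}$ lies in $U$ and its exponent is positive at every point of $K$.

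By \eqref{DC}, this frequency is rationally independent. The continuity theorem applies to it; in the continuous case we apply it to the first return cocycle on $\T^\nu$, which depends continuously on $(\omega,E,\lambda)$. By compactness, $\inf_KL>0$ on a neighbourhood of $\omega_{\delta_n}$. Since $U$ is arbitrary, we obtain an open dense set of frequencies. Intersecting these sets over the exhaustion gives the residual set.

In the discrete case, for fixed $\lambda$, we have $L\geq\log2$ when $|E|\geq3+|\lambda|\sup|V|$. So one compact set $K$ suffices to bound $L$ below on $\R$. The last statement of Theorem \ref{maindisc} then follows from the localization theorem. $\Box$

\section{Individual potentials and arithmetical conditions}

In this section we only consider the lattice operator \eqref{disc}.

\subsection{The two-frequency almost Mathieu operator}

Here the elliptic zones can be avoided by making the phase complex, a device taken from \cite{SS} and \cite{A15}.

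\medskip\noindent\textbf{Proof of Theorem \ref{amo}: }Let $\Sigma$ and $L^{(1)}$ be the spectrum and the exponent of the one-frequency operator with potential $2\lambda\cos2\pi(\theta_2+n\alpha_2)$. The set $\Sigma$ is nowhere dense \cite{AJ}. On $\C\setminus\Sigma$ the cocycle is uniformly hyperbolic and $L^{(1)}>0$. As above, it suffices to obtain a positive lower bound for $(\alpha,E)$ near $((0,\alpha_2),E_0)$, for each fixed $E_0\in\R$.

Let $L(\alpha,E;y)$ be the exponent of the cocycle of \eqref{disc} with $\theta_1$ replaced by $\theta_1+iy$. It is nonnegative, even and convex in $y$, and at most some constant $C_1$ for $|y|\leq1$ and $|E-E_0|\leq1$. Hence
\begin{equation}\label{convex}
L(\alpha,E;0)\leq L(\alpha,E;y)\leq L(\alpha,E;0)+C_1y\qquad(0\leq y\leq1).
\end{equation}
Since $\Sigma$ is nowhere dense,
$$l:=L((0,\alpha_2),E_0;0)=\int_\T L^{(1)}(E_0-2\lambda\cos2\pi\theta_1)\,d\theta_1>0 ,$$
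and we can choose $y\in(0,1)$ with $C_1y<l/4$ and $E_0\pm2\lambda\cosh2\pi y\notin\Sigma$. The ellipse $\theta_1\mapsto E_0-2\lambda\cos2\pi(\theta_1+iy)$ meets $\R$ only at these two points, so it avoids $\Sigma$. The complexified cocycle over the translation by $(0,\alpha_2)$ is therefore uniformly hyperbolic on $\T^2$.

Uniform hyperbolicity is an open condition on the translation and the cocycle, and the unstable direction, hence the exponent, depends continuously on both. So $L(\alpha,E;y)\geq3l/4$ for $(\alpha,E)$ near $((0,\alpha_2),E_0)$, and \eqref{convex} gives $L(\alpha,E;0)\geq l/2$. $\Box$

\subsection{A criterion for the absence of absolutely continuous spectrum}

Let $W=\lambda V$ be real analytic on $\T^\nu$, and let $\beta\in\T^\nu$ have finite order $Q\geq3$. The polynomials $E\mapsto\Delta(E,\theta)\mp2$ of the periodic operator $H_{\beta,\theta}$ are the characteristic polynomials of the $Q\times Q$ matrices
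\begin{equation}\label{matrices}
\operatorname{diag}\big(W(\theta+j\beta)\big)_{0\leq j<Q}+J_\pm ,
\end{equation}
where $J_\pm$ are constant symmetric matrices of norm at most $2$. Let $D_\beta(\theta)$ be the product of their two discriminants. It is holomorphic and bounded by $e^{CQ^2}$ on a fixed strip. The two ends of a gap are roots of the same polynomial, so each of the $Q-1$ gaps has length at least $e^{-CQ^2}|D_\beta(\theta)|^{1/2}$. If $D_\beta\not\equiv0$, we put
$$R_\beta=Q^2+\log^+\frac1{\max_{\T^\nu}|D_\beta|}.$$
Let $\mathcal N_\theta$ and $L_\theta$ be the integrated density of states and the exponent of $H_{\beta,\theta}$. Let $\mu_{m,\beta}(\theta)=\int E^m\,d\mathcal N_\theta(E)$, and denote by $\osc\mu_{m,\beta}$ its oscillation over $\T^\nu$.

\begin{prop}\label{criterion}
Let $\alpha\in\T^\nu$. Suppose there are points $\beta_n$ of orders $Q_n\to\infty$, with $D_{\beta_n}\not\equiv0$, and integers $m_n\geq1$, such that
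$$m_n+\log^+\frac1{\osc\mu_{m_n,\beta_n}}=o(\log Q_n),\qquad\operatorname{dist}(\alpha,\beta_n)\leq\exp(-Q_n^3R_{\beta_n}).$$
Then $L(\alpha,W,E)>0$ for almost every $E$.
\end{prop}

\dem We omit $W$ and the index $n$, which is taken large. Let $b=2+\sup|W|$, $R=R_\beta$ and $\epsilon=\exp(-Q^3R)$. Suppose that the set $Z=\{E:L(\alpha,E)=0\}\subset[-b,b]$ has positive measure.

\medskip\noindent\emph{First step: $L(\beta,\cdot)$ is small on most of $Z$.} This is a quantitative form of the semicontinuity argument of \cite{AD}. Let $z=E+i\eta$ with $|E|\leq b$ and $0<\eta<1$. Let $G_\alpha(j,j')$ be the Green function at $z$ of the restriction of $H_{\alpha,\theta}$ to $[1,\infty)$. Then
$$L(\alpha,z)=-\int\log|G_\alpha(1,1)|\,d\theta,\qquad|G_\alpha(1,1)|\geq\operatorname{Im}G_\alpha(1,1)\geq c\eta,$$
and the Combes--Thomas estimate gives $|G_\alpha(1,j)|\leq C\eta^{-1}e^{-c\eta j}$. The same holds for $\beta$. By the resolvent identity,
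$$|G_\alpha(1,1)-G_\beta(1,1)|\leq C\sum_{j\geq1}j\epsilon\,\eta^{-2}e^{-2c\eta j}\leq C\epsilon\eta^{-4},$$
so $|L(\alpha,z)-L(\beta,z)|\leq C\epsilon\eta^{-5}$. The Thouless formula shows that both exponents increase with $\eta$, and that $\int_\R\big(L(\alpha,E+i\eta)-L(\alpha,E)\big)dE=\pi\eta$. Taking $\eta=\epsilon^{1/6}$, we get
\begin{equation}\label{small}
L(\beta,E)=\int_{\T^\nu}L_\theta(E)\,d\theta\leq Ce^{-Q^3R/12}
\end{equation}
for all $E\in Z$ outside a set of measure $\pi\sqrt\eta$.

\medskip\noindent\emph{Second step: most energies of $Z$ cross no gap.} Let $\theta',\theta''$ be points where $\mu_{m,\beta}$ is maximal and minimal. Join them by a path $\theta(t)$, $0\leq t\leq2$, made of two straight segments of bounded length which meet at a maximum of $|D_\beta|$. Apply Lemma \ref{sub}.1 to $\log|D_\beta|-CQ^2$ on each segment. We find that the set $\mathcal T$ of $t$ with $|D_\beta(\theta(t))|<e^{-Q^2R}$ has measure at most $C/Q^2$. The midpoints $E_j(t)$ of the $Q-1$ gaps, open or closed, are uniformly Lipschitz by (F1). So $\bigcup_jE_j(\mathcal T)$ has measure at most $C/Q$. Remove this set and that of the first step from $Z$. What remains is a set $Z'$ with $|Z'|\geq|Z|/2$.

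Let $E\in Z'$. If $E=E_j(t)$, then $t\notin\mathcal T$, and the gap has length $g\geq e^{-CQ^2R}$. For $\theta$ in a ball of radius $cg$, the energy $E$ is at distance at least $g/4$ from the spectrum, so $L_\theta(E)\geq cg$ by the Combes--Thomas estimate. Then $L(\beta,E)\geq cg^{\nu+1}$, contradicting \eqref{small}. So $E$ never meets a midpoint along the path, and
$$|\mathcal N_{\theta'}(E)-\mathcal N_{\theta''}(E)|\leq1/Q .$$
Moreover $L_\theta(E)\leq1/Q$ for every $\theta$. Otherwise $|\Delta(E,\theta)|>3$ at some point; since $|\nabla_\theta\Delta|\leq e^{CQ}$, this gives $L(\beta,E)\geq e^{-CQ}$, again contradicting \eqref{small}.

\medskip\noindent\emph{Third step: the moments.} The function
$$F(z)=\int\log(z-E)\,d(\mathcal N_{\theta'}-\mathcal N_{\theta''})(E)$$
is holomorphic on the complement of $[-b,b]$ in the Riemann sphere, and the coefficient of $z^{-m}$ in its expansion at infinity is $-\frac1m\osc\mu_{m,\beta}$. We have $\operatorname{Re}F=L_{\theta'}-L_{\theta''}$ and $|\operatorname{Im}F|\leq\pi$, so $|F|\leq C$. By the second step, $|F(E+i0)|\leq5/Q$ on $Z'$. The harmonic measure of the upper side of $Z'$, seen from the circle $|z|=2b$, is bounded below independently of $n$. The two constants theorem gives $|F|\leq CQ^{-c}$ on this circle. By Cauchy's inequality,
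$$\osc\mu_{m,\beta}\leq Cm(2b)^mQ^{-c},$$
which contradicts the hypothesis. $\Box$

\bigskip\noindent
To apply the criterion, let $h_m(\theta)$ be the $(0,0)$ entry of $H_{\beta,\theta}^m$. Then $\mu_{m,\beta}(\theta)=\frac1Q\sum_{j<Q}h_m(\theta+j\beta)$, and so
\begin{equation}\label{osc}
\osc\mu_{m,\beta}\geq|\hat h_m(k)|\qquad\text{if }k\neq0\text{ and }\langle k,\beta\rangle\in\Z .
\end{equation}

\subsection{Possible choices of frequencies}\label{choices}

For trigonometric polynomials, the criterion becomes an explicit arithmetical condition.

\begin{cor}\label{explicit}
Let $V$ be a real trigonometric polynomial, and let $k,k'$ be linearly independent vertices of the convex hull of the support of $\hat V$. Suppose there are points $\beta_n$ of orders $Q_n\to\infty$ and integers $1\leq m_n=o(\log Q_n)$ such that
$$m_n\langle k,\beta_n\rangle\in\Z,\qquad\langle k',\beta_n\rangle\text{ has order }Q_n\text{ in }\T,\qquad\operatorname{dist}(\alpha,\beta_n)\leq e^{-Q_n^6}.$$
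Then for every $\lambda\neq0$, $L(\alpha,\lambda V,E)>0$ for almost every $E$.
\end{cor}

\dem The convex hull is symmetric, so there is a linear form whose maximum on it is positive and attained only at $k$. Hence a product of fewer than $m$ translates of $V$ has no Fourier mode $mk$, and in a product of $m$ translates this mode arises only from the mode $k$ of each factor. Now $h_m-(\lambda V)^m$ is a linear combination of products of fewer than $m$ translates. So $\hat h_m(mk)=(\lambda\hat V(k))^m$, and \eqref{osc} gives the first hypothesis of Proposition \ref{criterion}.

By \eqref{matrices}, $D_\beta$ is a polynomial in the functions $W_j=\lambda V(\cdot+j\beta)$. Its degree is $N=2Q(Q-1)$ and its top homogeneous part is $\prod_{i<j}(W_i-W_j)^4$. By the same argument,
$$\hat D_\beta(Nk')=(\lambda\hat V(k'))^N\prod_{i<j}(\zeta^i-\zeta^j)^4,\qquad\zeta=e^{2\pi\sqrt{-1}\,\langle k',\beta\rangle}.$$
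Here $\zeta$ is a primitive $Q$-th root of unity, so the product has modulus $Q^{2Q}$. Thus $R_\beta\leq C_\lambda Q^2$, and $Q^3R_\beta\leq Q^6$ for large $Q$. $\Box$

\bigskip\noindent\textbf{Proof of Theorem \ref{every}: }The support of $\hat V$ generates a group of rank at least $2$.

\medskip\noindent\emph{Trigonometric polynomials.} Choose $k,k'$ as in Corollary \ref{explicit}. After an automorphism of the torus, $k=(k_1,0,\dots,0)$ and $k'_2\neq0$. For a prime $q$ not dividing $k_2'$, put $Q=q^{q^2}$ and consider the points
$$\beta=\Big(\frac{p_1}q,\frac{p_2}Q,\frac{p_3}q,\dots,\frac{p_\nu}q\Big),\qquad p_i\in\Z,\quad q\nmid p_2 .$$
They are $C/q$-dense. Both $\beta$ and $\langle k',\beta\rangle$ have order $Q$, while $q\langle k,\beta\rangle\in\Z$ and $q=o(\log Q)$. The set of $\alpha$ which are at distance less than $e^{-Q^6}$ from such a point, for infinitely many $q$, is a dense $G_\delta$. Corollary \ref{explicit} applies to all of them.

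\medskip\noindent\emph{Other potentials.} A basis of the group generated by the support of $\hat V$ defines an open surjective homomorphism onto a torus of dimension at least $2$, through which $V$ factors. It preserves exponents, and preimages of residual sets are residual. So we may assume that the support generates $\Z^\nu$, in which case $V$ has no nonzero period.

If $\beta$ has order $Q\geq3$, the analytic functions $V(\cdot+j\beta)$, $0\leq j<Q$, are then pairwise distinct. Hence they take distinct values at some point $\theta_\beta$. At this point the matrices \eqref{matrices} have simple spectrum for large $\lambda$, so $D_\beta(\theta_\beta)$ is a nonzero polynomial in $\lambda$. Let $\mathcal E$ consist of $0$ and the real roots of these countably many polynomials.

Fix $\lambda\notin\mathcal E$. Let $\mathcal G_n$ be the union of the open balls of centre $\beta$ and radius $\exp(-Q^3R_\beta)$, over all $\beta$ of finite order $Q$ such that
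$$1+\log^+\frac1{\osc\mu_{1,\beta}}\leq\frac{\log Q}n .$$
Since $h_1=\lambda V$, \eqref{osc} shows that for each $k\neq0$ with $\hat V(k)\neq0$, all points of sufficiently large order of the group $\{\beta:\langle k,\beta\rangle\in\Z\}$ are among the centres. They are dense in this group because $\nu\geq2$. The group itself is $C/|k|$-dense in $\T^\nu$, and $|k|$ can be taken arbitrarily large. So $\mathcal G_n$ is open and dense, and Proposition \ref{criterion} applies to every $\alpha\in\bigcap_n\mathcal G_n$. $\Box$

\paragraph{A doubly exponential example}
Let $a_1=1$, $b_n=4^{a_n}$, $a_{n+1}=2^{7b_n}$, and
$$\alpha=\Big(\sum_{n\geq1}2^{-a_n},\ \sum_{n\geq1}2^{-b_n}\Big).$$
For $V=2\cos2\pi\theta_1+2\cos2\pi\theta_2$, Corollary \ref{explicit} applies to the partial sums, with $k=(1,0)$, $k'=(0,1)$, $m_n=2^{a_n}$ and $Q_n=2^{b_n}$. So at this frequency the two-frequency almost Mathieu operator has no absolutely continuous spectrum at any nonzero coupling. The following lemma shows that $\alpha$ is rationally independent, and that a doubly exponential approximation function is already compatible with this behaviour.

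\begin{lem}
For all large $|k|$, $\|\langle k,\alpha\rangle\|_\T\geq\exp(-\exp|k|^{15})$.
\end{lem}

\dem Let $c_1<c_2<\dots$ be the sequence $a_1,b_1,a_2,\dots$. Then $\langle k,\alpha\rangle=\sum_l\kappa_l2^{-c_l}$, where $\kappa_l$ is alternately $k_1$ and $k_2$. Let $i$ be the first index with $2^{c_i}\geq|k|^2$, and take $j\in\{i,i+1\}$ with $\kappa_j\neq0$. Modulo $1$, the number $2^{c_{j-1}}\langle k,\alpha\rangle$ equals $\sum_{l\geq j}\kappa_l2^{c_{j-1}-c_l}$. For large $|k|$, the modulus of this sum lies between $2^{c_{j-1}-c_j-1}$ and $\frac12$. Hence $\|\langle k,\alpha\rangle\|_\T\geq2^{-c_{i+1}-1}$. Finally $y=2^{c_{i-1}}$ is less than $|k|^2$, and the recursion gives $c_{i+1}\leq4^{y^7}\leq4^{|k|^{14}}$. $\Box$

\end{document}
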